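\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\R}{\mathcal R}
\newcommand{\half}{\lfloor d/2\rfloor}

\title{On dominance reporting and incidences\\ in semilinear set systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that dominance reporting in $\RR^d$, with polylogarithmic query overhead, can be done on a pointer machine in space $O(n(\log n/\log\log n)^{\half-1})$. This matches a lower bound of Chazelle from 1990 and lowers the previous exponent $d-3$ for every $d\geq 5$. We also show that $\half-1$ is the correct power of $\log n$ in Zarankiewicz's problem for graphs defined by $d$ linear inequalities.
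\end{abstract}

\section{Introduction}

For $x,y\in\RR^d$, write $x<y$ if $x_a<y_a$ for every $a\in[d]:=\{1,\dots,d\}$, and define $x\leq y$ in the same way. The \emph{orthant} with apex $q\in\RR^d$ is
$$S_q:=\{x\in\RR^d: x<q\},$$
and its \emph{trace} on a finite set $A$ is $S_q\cap A$. The \emph{dominance reporting problem} asks us to store $A$ so that, given $q$, this trace can be listed quickly. We work on a \emph{pointer machine}. Here a data structure is a directed graph of bounded outdegree whose nodes hold boundedly many numbers, and its \emph{size} is the number of nodes. A query starts at a fixed node, follows pointers, and must reach a node holding each point that it reports.

Orthants are universal among set systems defined by $d$ linear inequalities. Indeed, the map $x\mapsto(f_1(x),\dots,f_d(x))$ turns every set $\{x: f_a(x)<g_a(y)\text{ for all }a\in[d]\}$ into an orthant. In particular, they account for all polyhedra with $d$ prescribed facet normals, such as boxes in $\RR^{\half}$ and homothets of a simplex in $\RR^{d-1}$. We determine how much space dominance reporting requires.

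\begin{thm}\label{thm:main}
For every $d\geq2$ there is a constant $c$ such that every set of $n$ points in $\RR^d$ can be stored in a pointer machine structure of size
$$O\left(n\left(\frac{\log n}{\log\log n}\right)^{\half-1}\right)$$
that lists the trace of any orthant in time $O(\log^c n+t)$, where $t$ is the size of the trace.
\end{thm}

Since boxes in $\RR^{\half}$ are a special case, the following classical result shows that the size in Theorem~\ref{thm:main} is optimal up to a constant factor, for every $d$ and however large $c$ is taken.

\begin{fact}[Chazelle~\cite{chazelle90}]\label{fact:chazelle}
Fix $h$ and $c$. A pointer machine structure for $n$ points in $\RR^h$ that lists the $t$ points in any axis-parallel box in time $O(\log^c n+t)$ has size $\Omega(n(\log n/\log\log n)^{h-1})$ in the worst case.
\end{fact}

Earlier upper bounds start from dimension three, where linear space suffices (see Chazelle and Edelsbrunner~\cite{ce87} and Afshani~\cite{afshani08}), and add one coordinate at a time using range trees~\cite{bentley80}. To our knowledge, the smallest size obtained in this way is $O(n(\log n/\log\log n)^{d-3})$, due to Afshani, Arge, and Larsen~\cite{aal09}. This agrees with Fact~\ref{fact:chazelle} for $d\leq4$, but leaves a gap in the exponent for every $d\geq5$.

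The same gap occurs in extremal combinatorics. Given finite sets $P,Q\subseteq\RR^d$, an \emph{incidence} is a pair $(p,q)\in P\times Q$ with $p<q$. The incidences are the edges of a bipartite graph, which we call a \emph{dominance graph}. These are also known as the graphs of Ferrers dimension at most $d$. Let $z_d(n,k)$ be the largest number of edges in a $K_{k,k}$-free dominance graph in $\RR^d$ with at most $n$ vertices.

Basit, Chernikov, Starchenko, Tao, and Tran~\cite{bcstt} proved that $z_d(n,k)=O_k(n\log^d n)$. Chan and Har-Peled~\cite{chp} found the exact order of growth for points and boxes. The best exponent we know of for general orthants is again $d-3$; see~\cite{chp,coz}. Hunter, Milojevi\'c, Sudakov, and Tomon~\cite{hmst} determined the exponent for semilinear graphs in terms of the dimension of the ambient space, which gives $d-1$ here. We determine it in terms of the number of inequalities.

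\begin{thm}\label{thm:zar}
For every $d\geq2$ there are $C_1,C_2>0$ such that, for all $k\geq2$ and all large $n$,
$$C_1\, n\left(\frac{\log n}{\log\log n}\right)^{\half-1}\leq z_d(n,k)\leq C_2\,kn(\log n)^{\half-1}(\log\log n)^{d^2/4}.$$
In particular, $z_d(n,k)=n(\log n)^{\half-1+o(1)}$ for fixed $k$.
\end{thm}

The lower bound is the known one for boxes~\cite{chazelle90,chp}. On a finite set, a weak inequality can be replaced by a strict one. Hence the upper bound, multiplied by $s$, holds for every $K_{k,k}$-free semilinear graph defined by a disjunction of $s$ systems of at most $d$ linear inequalities.

Our approach has a parallel in the work of Basit and Tran~\cite{bt} on the shatter function of semilinear set systems. To count traces, they view a set through \emph{windows} in which its shape is simple, replace each half-line by its endpoint (a \emph{critical point}), and discard any coordinate that is determined by the others. We take similar steps for the monotone surface bounding a finite point set from above. We use none of their results, and our windows are chosen adaptively at all scales.

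We remark that two finer questions are left open. Theorem~\ref{thm:zar} does not determine the power of $\log\log n$. Also, we make no attempt to optimize $c$ in Theorem~\ref{thm:main}, and it is larger than the query exponent of the bigger structures in~\cite{aal09}.

\section{Proof overview and organization}

Throughout, $d$ is fixed, implied constants depend only on $d$, and logarithms are to base $2$. Point sets may contain repeated elements, since these arise when coordinates are deleted.

Say that a coordinate $a$ is \emph{settled} for a set $Y$ and an apex $q$ if $y_a<q_a$ for all $y\in Y$. A settled coordinate can be deleted without changing the trace on $Y$. A range tree settles one coordinate at the cost of a logarithmic factor in space. We will settle two coordinates at the same cost, and then use induction from $d-2$ to $d$.

This is done in two steps. In Step~1 (Sections~\ref{sec:windows} and~\ref{sec:separated}), we assume that the apex does not lie below any of the points. In Step~2 (Section~\ref{sec:mainproof}), we remove this assumption.

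\subsection{Step 1: Settling two coordinates at once}

Consider finite subsets of a large integer grid that lie on the planes
$$\Pi_1=\{x\in\RR^3: x_1+x_2+x_3=0\}\quad\text{and}\quad\Pi_2=\{x\in\RR^3:x_1+x_2=0\}.$$
For $\Pi_1$, subdivide the grid repeatedly into cubes. Suppose a cube meets $S_q$ and has at most one settled coordinate. Then it meets one of the three axis-parallel lines through $q$. On $\Pi_1$ each coordinate is a function of the other two, so such a line meets only boundedly many occupied cubes of each size. It follows that $S_q$ is handled by a few cubes, each with two settled coordinates.

For $\Pi_2$ this fails, because a line in the third direction can meet every occupied cube. The remedy is never to subdivide the third coordinate, which is the one that is not determined by the others.

A general point set may switch between these behaviors from place to place and from scale to scale. We therefore decide separately in each window. We cut a window only in a \emph{critical} direction, meaning the direction of an edge of the window that crosses the upper boundary of the point set. The line carrying this edge crosses the boundary exactly once. Thus the position of the window in the critical direction is determined, up to a few choices, by its position in the other directions. This is enough to recover the count that we had for $\Pi_1$.

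For Theorem~\ref{thm:zar}, the apexes are vertices too, and each of them must also take part in only about $\log n$ subproblems. In Section~\ref{sec:separated} we give a second, symmetric decomposition with this property. It is responsible for the powers of $\log\log n$.

\subsection{Step 2: Removing the assumption}

For incidences this step is immediate. If an apex of degree at least $k$ lies below a point of degree at least $k$, then their neighbors form a $K_{k,k}$.

For reporting, we peel the points into layers of minima, as is customary in dimension three, and bundle consecutive layers into groups. An apex can lie below a point only in the last group that it visits. Every earlier group contributes enough output to pay for the time spent on it. This way of charging is Chazelle's filtering search~\cite{chazelle86}.

\section{Critical windows}
\label{sec:windows}

Throughout this section, $d\geq2$, $b\geq2$ and $L\geq1$ are integers, and $N=b^L$. Points and apexes have integer coordinates in $[0,N)$. We fix a non-empty finite set $X$ of points and let
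$$D:=\{y\in\ZZ^d: y\leq x\text{ for some }x\in X\}.$$

\subsection{Windows and critical directions}

A \emph{standard interval} of \emph{level} $\ell\in\{0,\dots,L\}$ is an interval $[ib^\ell,(i+1)b^\ell)\subseteq[0,N)$ with $i\in\ZZ$. Two standard intervals are either nested or disjoint.

\begin{defn}[Windows]
A \emph{window} is a product $W=W_1\times\dots\times W_d$ of standard intervals $W_a=[\alpha_a,\beta_a)$, called its \emph{sides}. Its \emph{corners} are the elements of $\prod_a\{\alpha_a,\beta_a\}$. We say that $W$ is
\begin{enumerate}[label=(\alph*)]
\item \emph{$a$-critical} if two corners differ only in coordinate $a$, the lower one is in $D$, and the upper one is not;
\item \emph{$a$-aligned} with $q$ if $q_e\in W_e$ for every $e\neq a$.
\end{enumerate}
\end{defn}

The next lemma is where a determined coordinate is discarded from the count.

\begin{lem}\label{lem:critical}
For every $q$ and $a$, at most $2^{d-1}(L+1)^d$ windows are both $a$-critical and $a$-aligned with $q$.
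\end{lem}
\begin{proof}
There are $(L+1)^d$ choices for the levels of the sides. Once these are fixed, alignment determines $W_e$ for every $e\neq a$. This leaves $2^{d-1}$ choices for the line in direction $a$ through the two corners that witness criticality. Since $D$ is closed downwards, it meets this line in the integer points of a half-line $\{y_a\leq m\}$, with $m\in\ZZ$. Criticality gives $\alpha_a\leq m<\beta_a$. So $W_a$ is the unique standard interval of the chosen level that contains $m$.
\end{proof}

\subsection{The window tree}

We build a variant of the $k$-d tree~\cite{bentley75}. If a window meets $X$, then its lowest corner $\alpha$ is in $D$. If moreover its highest corner $\beta$ is not in $D$, then the window is $a$-critical for some $a$. This is seen by moving from $\alpha$ to $\beta$ one coordinate at a time.

\begin{defn}[Window tree]
The nodes of the tree $\T$ are windows that meet $X$, and its root is $[0,N)^d$. A node $W$ with $\beta\in D$ is an \emph{inner leaf}. At any other node, choose $a$ such that $W$ is $a$-critical.
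\begin{enumerate}[label=(\alph*)]
\item If $W_a$ has length $1$, then $W$ is a \emph{thin leaf}.
\item Otherwise, we \emph{cut} $W$ in direction $a$. That is, we divide $W_a$ into $b$ standard intervals, and take as children those of the $b$ resulting windows that meet $X$.
\end{enumerate}
\end{defn}

Each cut lowers the level of one side, so $\T$ has depth at most $dL$. Distinct nodes are distinct windows, and the leaves partition $X$.

\begin{lem}\label{lem:aligned}
For every $q$ and $a$, the number of nodes of $\T$ that are $a$-aligned with $q$ is $O(bL^{d+1})$.
\end{lem}
\begin{proof}
The parent of an $a$-aligned node is $a$-aligned, so these nodes form a subtree containing the root. A node that is cut in a direction other than $a$ has at most one child in this subtree. A node that is cut in direction $a$ has at most $b$ children and is $a$-critical. By Lemma~\ref{lem:critical}, the subtree has at most $1+b\,2^{d-1}(L+1)^d$ leaves. Each path from the root to one of them has at most $dL+1$ nodes.
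\end{proof}

\subsection{Canonical subsets}

We say that $q$ is \emph{hidden} by $X$ if $q<x$ for some $x\in X$. The \emph{canonical subsets} of $X$ are the non-empty sets of the following two kinds:
\begin{enumerate}[label=(\roman*)]
\item $X\cap W$, where $W$ is a node of $\T$;
\item $\{x\in X\cap W: x_e\in I\}$, where $W$ is a leaf of $\T$, $e\in[d]$, and $I$ is a standard interval.
\end{enumerate}
A point lies in at most $dL+1$ sets of the first kind and $d(L+1)$ sets of the second.

\begin{prop}\label{prop:canonical}
There is a pointer machine structure of size $O(|X|L)$, with a node for each canonical subset, that on input $q$ does one of the following in time $O(b^2L^{d+2})$:
\begin{enumerate}[label=(\alph*)]
\item correctly declares that $q$ is hidden by $X$;
\item returns pairwise disjoint canonical subsets whose union contains $S_q\cap X$, together with two settled coordinates for each of them.
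\end{enumerate}
\end{prop}
\begin{proof}
Store $\T$, keeping the children of each node in a linked list. For each leaf and each $e\in[d]$, store the sets of kind (ii) in the $b$-ary tree given by inclusion of standard intervals. The total size is $O(|X|L)$.

Given $q$, we visit the root. On visiting a node $W$, we discard it if $q_a<\alpha_a$ for some $a$, since then $W$ misses $S_q$. Otherwise, each side $W_a$ either contains $q_a$ or satisfies $\beta_a\leq q_a$. In the second case we call the side \emph{low}, and coordinate $a$ is settled for $X\cap W$. We then apply the first of the following rules that fits.
\begin{enumerate}
\item If two sides are low, select $X\cap W$.
\item If $W$ is not a leaf, visit its children.
\item If exactly one side $W_a$ is low, choose $e\neq a$ and partition $[0,q_e)$ into at most $bL$ standard intervals. Select the corresponding non-empty sets of kind (ii). They contain $S_q\cap X\cap W$, and coordinates $a$ and $e$ are settled for each of them.
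\item Now $W$ is a leaf containing $q$. If it is an inner leaf, then $q<\beta\leq x$ for some $x\in X$, and we stop and declare $q$ hidden. If it is a thin leaf, then its points agree with $q$ in one coordinate, so none is in $S_q$, and we discard $W$.
\end{enumerate}
If $q$ is never declared hidden, the selected sets satisfy (b).

Rules 2--4 are applied only to nodes with at most one low side. Such a node is $a$-aligned with $q$ for some $a$, so by Lemma~\ref{lem:aligned} there are $O(bL^{d+1})$ of them. Each costs $O(bL)$ steps, including the inspection of its children. Every visited node is the root or one of these children, and the time bound follows.
\end{proof}

\section{Separated pairs}
\label{sec:separated}

Throughout this section, $d\geq2$ and $\nu\geq0$ are integers, and windows are taken with $b=2$ and $L=2^\nu$. Let $P$ and $Q$ be finite sets of integer points in $[0,2^L)^d$, whose elements we call \emph{vertices}. We assume that $(P,Q)$ is \emph{separated}, meaning that there are no $p\in P$ and $q\in Q$ with $q<p$.

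A \emph{block} is a pair $(P',Q')$ with $P'\subseteq P$ and $Q'\subseteq Q$ for which there are two distinct coordinates $a$ satisfying $p_a<q_a$ for all $p\in P'$ and $q\in Q'$. Our goal is the following symmetric counterpart of Proposition~\ref{prop:canonical}.

\begin{prop}\label{prop:blocks}
There is a family of blocks such that every incidence lies in $P'\times Q'$ for some block $(P',Q')$, and every vertex lies in $O(2^\nu(\nu+1)^{d-1})$ blocks.
\end{prop}

\subsection{Free coordinates}

Let $j\in\{0,\dots,\nu\}$ and $r=2^{\nu-j}$. A \emph{$j$-window} is a window $W$ whose sides have levels $\ell_1r,\dots,\ell_dr$ for some $\ell\in[2^j]^d$. We call $\ell$ its \emph{shape}. Divide each side $W_a$ into $2^r$ standard intervals of level $(\ell_a-1)r$, called \emph{slots}, and number them from left to right starting at $0$. For $x\in W$, let $\bar x_a\in[0,2^r)$ be the number of the slot containing $x_a$. Note that $\bar x_a<\bar y_a$ implies $x_a<y_a$.

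An incidence $(p,q)$ \emph{belongs} to $W$ if $p,q\in W$ and $\bar p<\bar q$. It belongs to exactly one $j$-window. Indeed, if $\lambda_a\geq1$ is the least level of a standard interval containing both $p_a$ and $q_a$, then this window has shape $\ell_a=\lceil\lambda_a/r\rceil$. In particular, for $j\geq1$ the shape of its $(j-1)$-window is $(\lceil\ell_a/2\rceil)_{a\in[d]}$.

\begin{defn}[Free and rigid]
Let $W$ be a $j$-window and $e\in[d]$.
\begin{enumerate}[label=(\alph*)]
\item A vertex $p\in P\cap W$ is \emph{$e$-free} in $W$ if no $x\in Q\cap W$ has $\bar x_a<\bar p_a$ for all $a\neq e$.
\item A vertex $q\in Q\cap W$ is \emph{$e$-free} in $W$ if no $z\in P\cap W$ has $\bar q_a<\bar z_a$ for all $a\neq e$.
\end{enumerate}
An incidence is \emph{$j$-rigid} if, in the $j$-window to which it belongs, neither endpoint is $e$-free for any $e$.
\end{defn}

Thus an endpoint is $e$-free when separation at that endpoint survives the deletion of coordinate $e$. Rigid incidences need all the coordinates, and this forces their shapes to move together.

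\begin{lem}\label{lem:chain}
Fix $j$ and a vertex $v$. The shapes of the $j$-windows of the $j$-rigid incidences at $v$ form a chain under $\leq$. In particular, there are at most $d2^j$ of them.
\end{lem}
\begin{proof}
Let $(p,q)$ and $(p',q')$ be $j$-rigid incidences at $v$, with windows $W,W'$ and shapes $\ell,\ell'$. Either $p=p'=v$ or $q=q'=v$, and in both cases $p<q'$. Suppose, for contradiction, that $\ell_e<\ell'_e$ and $\ell_f>\ell'_f$ for some $e,f\in[d]$.

Since $p$ is not $e$-free in $W$, there is $x\in Q\cap W$ lying in an earlier slot of $W$ than $p$ in every coordinate other than $e$. Since $q'$ is not $f$-free in $W'$, there is $z\in P\cap W'$ lying in a later slot of $W'$ than $q'$ in every coordinate other than $f$. We check that $x<z$.

For $a\notin\{e,f\}$, we have $x_a<p_a<q'_a<z_a$.

The side $W'_f$ contains $v_f$ and has level at most $(\ell_f-1)r$, so it lies inside the slot of $W_f$ that contains $v_f$. As $p_f\leq v_f$, the number $x_f$ is in an earlier slot of $W_f$. Since $z_f\in W'_f$, we get $x_f<z_f$.

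Similarly, $W_e$ lies inside the slot of $W'_e$ that contains $v_e$. As $v_e\leq q'_e$, the number $z_e$ is in a later slot of $W'_e$. Since $x_e\in W_e$, we get $x_e<z_e$.

Hence $x<z$ with $x\in Q$ and $z\in P$, contradicting separation. Finally, the sum of the coordinates strictly increases along a chain in $[2^j]^d$, which gives the last assertion.
\end{proof}

\subsection{Decomposition into blocks}

\begin{proof}[Proof of Proposition~\ref{prop:blocks}]
We use induction on $d$. Let $g_d(\nu)$ be the least number of blocks per vertex that always suffices, and set $g_1(\nu):=2^{\nu+1}$.

No incidence is $\nu$-rigid. Indeed, each side of a $\nu$-window has two slots, so $\bar q=(1,\dots,1)$ and $q$ is $e$-free for every $e$. Given an incidence, let $j$ be least such that it is not $j$-rigid, and let $W$ be its $j$-window. Choose an endpoint and a coordinate $e$ such that this endpoint is $e$-free in $W$. The \emph{class} of the incidence records $j$, $W$, $e$, and whether the chosen endpoint is in $P$ or in $Q$.

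We first count the classes at a vertex $v$. If $j\geq1$, the incidence is $(j-1)$-rigid. By Lemma~\ref{lem:chain}, there are at most $d2^{j-1}$ possibilities for the shape of its $(j-1)$-window. Each leaves $2^d$ possibilities for the shape of $W$, and $W$ is determined by its shape and $v$. If $j=0$, there is only one window. Hence, for each $j$, the incidences at $v$ fall into $O(2^j)$ classes.

Now fix a class, and let $P^*\subseteq P$ and $Q^*\subseteq Q$ be the sets of endpoints of its incidences. Replace each vertex $x$ by $\bar x$ and delete coordinate $e$. Either all of $P^*$ or all of $Q^*$ is $e$-free in $W$, so we obtain a separated pair in $[0,2^r)^{d-1}$, where $r=2^{\nu-j}$. The incidences of the class remain incidences of this pair. We claim that they can be covered with at most $g_{d-1}(\nu-j)$ blocks per vertex.

If $d\geq3$, this is the inductive hypothesis, since a block of the new pair is also a block of $(P,Q)$. Suppose $d=2$, let $a$ be the remaining coordinate, and put $m=\max_{p\in P^*}\bar p_a$. By separation, $\bar q_a\geq m$ for all $q\in Q^*$. So every incidence of the class satisfies
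$$\bar p_a<m\leq\bar q_a\qquad\text{or}\qquad\bar p_a=m<\bar q_a.$$
Also, $\bar p_e$ and $\bar q_e$ lie in the left and right halves, respectively, of some standard interval in $[0,2^r)$. Each choice of one of the two alternatives and of such an interval defines a block. A vertex lies in at most $2r=g_1(\nu-j)$ of these, proving the claim.

Summing over the classes, we obtain
$$g_d(\nu)\leq\sum_{j=0}^{\nu}O(2^j)\,g_{d-1}(\nu-j)=O\big(2^\nu(\nu+1)^{d-1}\big).\qedhere$$
\end{proof}

\section{Proof of the main theorems}
\label{sec:mainproof}

The induction for Theorem~\ref{thm:main} starts from the following result, which also covers dimension two.

\begin{fact}[Afshani~\cite{afshani08}]\label{fact:3d}
Every set of $m$ points in $\RR^3$ can be stored in a pointer machine structure of size $O(m)$ that lists the trace of any orthant in time $O(1+\log m+t)$, where $t$ is the size of the trace.
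\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replace each coordinate of a point or an apex by the number of distinct smaller values that this coordinate takes on the input points. This preserves the relation $x<q$. For an apex, it can be done in time $O(\log n)$ using $d$ balanced search trees. Set $b=\lceil\log n\rceil$, and let $L$ be least with $b^L>n$. Then all coordinates are integers in $[0,b^L)$, and $L=O(\log n/\log\log n)$.

Keeping $n$, $b$ and $L$ fixed, we prove the following by induction on $d$. Every set $A$ of at most $n$ integer points in $[0,b^L)^d$ has a structure of size $O(|A|L^{\half-1})$ with query time $O(\log^{c_d}n+t)$, for some constant $c_d$. For $d\in\{2,3\}$ this is Fact~\ref{fact:3d}. Suppose $d\geq4$.

For a non-empty $X\subseteq A$, define a structure $\R(X)$ as follows. Take the structure of Proposition~\ref{prop:canonical}. To each canonical subset $Y$ and each pair of coordinates, attach the inductive structure for $Y$ with these two coordinates deleted. As every point is in $O(L)$ canonical subsets, the size of $\R(X)$ is
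$$O\big(|X|\cdot L\cdot L^{\lfloor (d-2)/2\rfloor-1}\big)=O\big(|X|L^{\half-1}\big).$$
To query $\R(X)$, run the procedure of Proposition~\ref{prop:canonical}. If it returns canonical subsets, query each of them with its two settled coordinates deleted. Put
$$B:=\big\lceil b^2L^{d+2}\log^{c_{d-2}}n\big\rceil.$$
Then $\R(X)$ either correctly declares in time $O(B)$ that $q$ is hidden by $X$, or lists $S_q\cap X$ without repetition in time $O(B+|S_q\cap X|)$.

Let $A_1$ be the set of minimal elements of $A$ under $<$, let $A_2$ be the set of minimal elements of $A\setminus A_1$, and so on. These \emph{layers} have two properties:
\begin{enumerate}[label=(\roman*)]
\item if $x<x'$, then $x$ lies in an earlier layer than $x'$;
\item for every $x'\in A_{i+1}$ there is $x\in A_i$ with $x<x'$.
\end{enumerate}
Let $X_1$ be the union of the first $B$ layers, $X_2$ the union of the next $B$ layers, and so on. We call these sets \emph{groups}; the last may have fewer layers. Store $\R(X_j)$ for every group and $\R(A_i)$ for every layer, in linked lists. Each point occurs in two of these structures, so the total size is $O(|A|L^{\half-1})$.

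Given $q$, we query $\R(X_1),\R(X_2),\dots$ in turn, and act as follows at $X_j$.
\begin{enumerate}
\item Suppose $q$ is declared hidden by $X_j$. By (i), no later group meets $S_q$. We query $\R(A_i)$ for every layer $A_i$ of $X_j$ and then stop. If such a query declares $q$ hidden by $A_i$, then $S_q\cap A_i=\emptyset$ by (i), so no point is missed.
\item Suppose fewer than $B$ points are listed. Then we stop. Indeed, if a later group met $S_q$, then by (ii) each of the $B$ layers of $X_j$ would meet $S_q$.
\item Otherwise, we move to the next group, if there is one.
\end{enumerate}
This lists $S_q\cap A$. Every visited group except the last contributes at least $B$ points, so at most $t/B+1$ groups are visited. The first case occurs at most once and involves at most $B$ layers. The total time is therefore
$$O\big(B(t/B+1)+B^2+t\big)=O(B^2+t).$$
As $B$ is bounded by a fixed power of $\log n$, the induction is complete.
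\end{proof}

We turn to incidences. The base case and the lower bound are known, and short proofs of both are included in Appendix~\ref{app}.

\begin{proof}[Proof of Theorem~\ref{thm:zar}]
The lower bound is Lemma~\ref{lem:lower}. For the upper bound, fix $n$ and $k$. Let $\rho_d$ be the largest ratio of edges to vertices in a non-empty $K_{k,k}$-free dominance graph in $\RR^d$ with at most $n$ vertices. By Lemma~\ref{lem:base}, we have $\rho_2,\rho_3\leq128k$.

Suppose $d\geq4$, and take such a graph with $m$ vertices. Repeatedly delete vertices of degree less than $k$. This removes at most $km$ edges. Let $P$ and $Q$ be the remaining parts. The pair $(P,Q)$ is separated. Indeed, if $q<p$, then $p'<q<p<q'$ for every neighbor $p'$ of $q$ and every neighbor $q'$ of $p$, and these neighbors contain a $K_{k,k}$.

Replacing coordinates by their ranks, we may assume that they are integers in $[0,2^L)$, where $L=2^\nu=O(\log n)$. By Proposition~\ref{prop:blocks}, the remaining edges are covered by blocks, with each vertex in $O(\log n\,(\log\log n)^{d-1})$ of them. The graph induced on a block is $K_{k,k}$-free. It is also a dominance graph in $\RR^{d-2}$, because two of the inequalities always hold. Summing over the blocks gives
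$$\rho_d\leq k+O\big(\log n\,(\log\log n)^{d-1}\big)\,\rho_{d-2}.$$
We reach dimension two or three after $\half-1$ such steps. The exponents of $\log\log n$ add up to $(d-1)+(d-3)+\dots\leq d^2/4$, and the theorem follows from $z_d(n,k)\leq n\rho_d$.
\end{proof}

\appendix

\section{Known incidence bounds}
\label{app}

\subsection{Dimension three}

A bound of order $km$ in the next lemma appears in~\cite{chp}, and a much better constant is given in~\cite{coz}.

\begin{lem}\label{lem:base}
If $d\in\{2,3\}$, a $K_{k,k}$-free dominance graph in $\RR^d$ with $m$ vertices has at most $128km$ edges.
\end{lem}
\begin{proof}
By repeating a coordinate, we may assume $d=3$. We may also assume that no two vertices agree in any coordinate, since breaking ties with $Q$ before $P$ does not change the graph.

Let $Z$ be a set of vertices. Call $x\in Z$ \emph{central} in $Z$ if some two opposite open octants at $x$ each contain at least $k$ elements of $Z$. For a non-central $x$, choose from each of the four pairs of opposite octants one that contains fewer than $k$ elements of $Z$. There are $16$ possible choices. If $u$ elements make the same choice, then of any two of them, one lies in a chosen octant of the other. Hence $\binom u2\leq4(k-1)u$, and so $u\leq8k$. It follows that at most $128k$ elements of $Z$ are non-central.

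If there are more than $128km$ edges, then for some edge $(p,q)$ the vertex $p$ is central among the neighbors of $q$, and $q$ is central among the neighbors of $p$. There are four ways to pick one of the two witnessing octants at $p$ and one of the two at $q$. For each coordinate $a$, exactly one of these ways has the first octant above $p_a$ and the second below $q_a$. Since there are only three coordinates, some way avoids all three events. Take $k$ neighbors $p'$ of $q$ in its first octant and $k$ neighbors $q'$ of $p$ in its second. For each $a$, we have $p'_a<p_a<q'_a$ or $p'_a<q_a<q'_a$. These vertices form a $K_{k,k}$, a contradiction.
\end{proof}

\subsection{The lower bound}

The following construction is a version of Chazelle's~\cite{chazelle90}.

\begin{lem}\label{lem:lower}
With $h=\half$, we have $z_d(2n,2)=\Omega(n(\log n/\log\log n)^{h-1})$.
\end{lem}
\begin{proof}
For $h=1$ a star suffices, so suppose $h\geq2$. Let $u=\lfloor\gamma\log n/\log\log n\rfloor$ and $T=u^{h-1}$, where $\gamma=\gamma(h)>0$ is small enough that $(2^hT)^{(h-1)u}\leq n/T$ for large $n$. By Bertrand's postulate, there are distinct primes $b_1,\dots,b_{h-1}\in(2T,2^hT]$. Set $b_h=2$. For each $e\in[u]^{h-1}$, choose $e_h\geq0$ so that
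$$m_e:=b_1^{e_1}\cdots b_h^{e_h}\in\left(\frac n{2T},\frac nT\right].$$

Consider the membership graph between the integers $0,\dots,n-1$ and the residue classes modulo the $T$ numbers $m_e$. There are at most $n$ classes and exactly $nT$ edges. Distinct classes with the same modulus are disjoint. If $e\neq e'$, we may assume $e_i<e'_i$ for some $i<h$, and then $\operatorname{lcm}(m_e,m_{e'})\geq b_im_e>n$. So two classes share at most one of our integers, and the graph is $K_{2,2}$-free.

Order the integers $0,\dots,n-1$ lexicographically by their base-$b_i$ digits, starting from the least significant. In this order, each residue class modulo a power of $b_i$ is an interval. Map each integer to the tuple of its ranks in these $h$ orders. By the Chinese remainder theorem, each of our classes is then the trace of an open box in $\RR^h$. The map $x\mapsto(x,-x)$ turns these boxes into orthants in $\RR^{2h}$. If $d$ is odd, we repeat one coordinate.
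\end{proof}

\end{document}
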